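\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\PU}{\mathsf{PU}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}

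\title{A non-rigidity result for proper holomorphic maps into the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a negatively curved compact K\"ahler surface whose universal cover embeds holomorphically, equivariantly, and quasi-isometrically in the unit ball of $\Cb^3$ as a non-linear hypersurface. Its fundamental group is a Zariski dense convex co-compact subgroup of $\PU(3,1)$ whose limit set is a three-sphere.
\end{abstract}

\maketitle

\section{Introduction}

A proper holomorphic map between balls of dimension at least two is expected to be linear if it extends continuously to the boundary and its symmetries act co-compactly. We show that this fails, already in codimension one, when the source ball is replaced by a simply connected K\"ahler surface of negative curvature. Background on such rigidity problems can be found in~\cite{Huang}.

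Let $\Bb^M\subset\Cb^M$ be the unit ball, with its complex hyperbolic metric and its automorphism group $\Aut(\Bb^M)=\PU(M,1)$. As in D'Angelo--Xiao~\cite{DX}, the symmetries of a holomorphic map $f:Y\to\Bb^M$ form the group
$$
\mathsf{G}_f:=\left\{(\phi,\psi)\in\Aut(Y)\times\Aut(\Bb^M):\psi\circ f=f\circ\phi\right\}.
$$
There are two familiar situations in which $\mathsf{G}_f$ acts co-compactly on a surface $Y$.

\begin{example}\label{ex:known}
The first is the linear embedding $\Bb^2\to\Bb^3$. For the second, take a smooth ample surface in a compact quotient of $\Bb^3$, let $Y\subset\Bb^3$ be its preimage, and let $f$ be the inclusion. This $Y$ is not linear, but it is not contractible and it accumulates on all of $\partial\Bb^3$.
\end{example}

For proper maps between balls, D'Angelo--Xiao~\cite{DX} showed that a rational map with non-compact $\mathsf{G}_f$ is linear up to automorphisms. Gevorgyan--Wang--Zimmer~\cite{GWZ} replaced rationality by $\mathcal{C}^2$ boundary regularity. Huang--Park--Skenderi--Srimurthy--Wen--Zimmer~\cite{HPSSWZ} reached H\"older exponents greater than $1/2$, assuming that the symmetries of the source are Zariski dense. Our result goes in the opposite direction.

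\begin{theorem}\label{thm:main}
There exist a smooth projective surface $X$, a representation $\rho:\pi_1(X)\to\PU(3,1)$, and a $\rho$-equivariant proper holomorphic embedding $f:\widetilde X\to\Bb^3$ of the universal cover with the following properties.
\begin{enumerate}
\item The K\"ahler metric induced by $f$ has negative sectional curvature, and
$$
\tfrac16\dist_{\widetilde X}(z,w)\le\dist_{\Bb^3}(f(z),f(w))\le\dist_{\widetilde X}(z,w)
$$
for all $z,w\in\widetilde X$. In particular, $\widetilde X$ is diffeomorphic to $\Rb^4$, and $f$ extends to a topological embedding of the closed $4$-ball $\widetilde X\cup\partial_\infty\widetilde X$ into $\overline{\Bb^3}$.
\item The representation $\rho$ is faithful, convex co-compact, and Zariski dense. The manifold $\rho(\pi_1(X))\backslash\Bb^3$ is diffeomorphic to a complex line bundle over $X$.
\item $c_1^2(X)/c_2(X)=20993/6999=2.9994\ldots$, and $\pi_1(X)$ is not isomorphic to a lattice in any $\PU(m,1)$.
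\end{enumerate}
\end{theorem}

\begin{remark}
We know of no earlier convex co-compact subgroup of $\PU(M,1)$ which is an infinite K\"ahler group and is not virtually isomorphic to a lattice in some $\PU(m,1)$. Negatively curved compact K\"ahler surfaces not covered by the ball go back to Mostow--Siu~\cite{MS}. The point here is that the surface is a deformation retract of a complete complex hyperbolic manifold.

For compact curves, non-linear equivariant holomorphic maps with convex co-compact holonomy were constructed by Bronstein~\cite{Bronstein}. In higher dimensions one cannot obtain examples by deforming the linear embedding, by the rigidity theorems of Goldman--Millson~\cite{GM} and Corlette~\cite{Corlette}.
\end{remark}

Theorem~\ref{thm:main} should be compared with the following problem, which motivates both~\cite{GWZ} and~\cite{HPSSWZ}; see also~\cite[Problem 3.2]{Huang}.

\begin{conjecture}\label{conj}
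Let $\Gamma<\PU(m,1)$ be a uniform lattice, where $m\ge2$. Then every convex co-compact representation $\Gamma\to\PU(M,1)$ leaves invariant a totally geodesic copy of $\Bb^m$.
\end{conjecture}

For $M\le2m-1$ this is a theorem of Yue~\cite{Yue}, based on work of Cao--Mok~\cite{CaoMok}. We do not settle Conjecture~\ref{conj}, since our surface is not a ball quotient. What Theorem~\ref{thm:main} shows is that convex co-compactness and holomorphicity do not by themselves force rigidity in dimension two, even in the codimension where the conjecture is known. A surface of general type is a ball quotient exactly when $c_1^2=3c_2$. So for $(m,M)=(2,3)$, Yue's theorem becomes false if this equality is relaxed to $c_1^2\ge2.999\,c_2$.

The surface $X$ is a finite cover of an orbifold built from a conic in $\Pb^2$ of order $3$ and three tangent lines of orders $2$, $5$, and $7$. Orbifolds on this configuration were studied by Uluda\u{g}~\cite{Uludag}, among others. When the reciprocals of the orders of the lines add up to $5/6$, one meets ball quotients of Deligne--Mostow and Mostow~\cite{DM,Mostow}. Our orders narrowly miss this condition:
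$$
\frac12+\frac15+\frac17=\frac56+\frac1{105}.
$$
We use a theorem of Simpson~\cite{Simpson} to immerse the universal cover in $\Bb^3$. The second fundamental form turns out to be a multiple of an explicit tensor, as in the classical description of surfaces in $\Pb^3$ by differential systems of rank four~\cite{SY}. Its integral over certain curves is small because $1/105$ is small.

The main work is to turn this integral bound into a pointwise bound less than one. We do this by combining a Schwarz lemma of Ahlfors--Yau type~\cite{Yau} with a one variable estimate for the $(2,5,7)$ triangle group. The theorem then follows by the convexity argument familiar from almost-Fuchsian surfaces~\cite{Uhlenbeck}.

\section{Reminders}

We give $\Bb^M$ the K\"ahler metric with potential $-\log(1-\norm{z}^2)$. It agrees with the Euclidean metric at the origin, and its sectional curvatures lie in $[-4,-1]$. The Levi form of a function $\varphi$ is denoted by
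$$
\Lc(\varphi;v)=\sum_{j,k}\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}v_j\bar v_k.
$$

Let $f:Y\to\Bb^3$ be a holomorphic immersion of a complex surface, with induced metric $g$ and normal bundle $N=f^*T\Bb^3/TY$. After applying an automorphism, the image of a neighborhood of any given point is a graph
$$
z_3=\tfrac12A(z,z)+O(\norm{z}^3),\qquad z=(z_1,z_2).
$$
This defines the second fundamental form $A$. It is a holomorphic section of $S^2T^*Y\otimes N$, since it agrees with the projective second fundamental form. A geodesic of $Y$ with unit tangent vector $v$ has geodesic curvature $\norm{A(v,v)}$ in $\Bb^3$. For a unitary basis $e_1,e_2$, put
$$
R(v):=\norm{A(v,e_1)}^2+\norm{A(v,e_2)}^2.
$$

\begin{lemma}\label{lem:curvature}\
\begin{enumerate}
\item If $\nu$ is a non-vanishing local holomorphic section of $N$, then
$$
\Lc(\log\norm{\nu}^2;v)=\norm{v}^2-R(v).
$$
\item The form $\frac{i}{2\pi}\sum R_{j\bar k}\,dz_j\wedge d\bar z_k$ is $\frac14$ of the Chern form of $K_Y\otimes N^3$.
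\item If $\alpha$ is a non-vanishing local holomorphic $1$-form and $e$ is a unit vector orthogonal to $\ker\alpha$, then
$$
\Lc(\log\norm{\alpha}^2;v)\ge-\norm{v}^2-\abs{\ip{v,e}}^2-\norm{A(v,e)}^2.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates above,
$$
g_{j\bar k}=(1+\norm{z}^2)\delta_{jk}+\bar z_jz_k+A(z,e_j)\overline{A(z,e_k)}+O(\norm{z}^3).
$$
So $\log\det g=3\norm{z}^2+R(z)+O(\norm{z}^3)$. For the ambient metric, the logarithm of the determinant is $4\norm{z}^2+O(\norm{z}^3)$ along the graph. The ambient determinant divided by $\det g$ is the squared norm of $\partial/\partial z_3$ in $N$. This gives (1) and (2).

For (3), we may take $e=e_1$. Then $\norm{\alpha}^2\ge\abs{\alpha(\partial/\partial z_1)}^2/g_{1\bar1}$, with equality at the origin. So at the origin $\Lc(\log\norm{\alpha}^2;v)\ge-\Lc(\log g_{1\bar1};v)$.
\end{proof}

On an orbifold, all bundles, sheaves, divisors, and metrics are understood to be given equivariantly on charts. The slope of a sheaf $\Fc$ on a surface, with respect to a class $\omega$, is $c_1(\Fc)\cdot\omega/\rank\Fc$.

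\begin{theorem}[Simpson]\label{thm:simpson}
Let $\Xc$ be a compact connected K\"ahler orbifold of dimension two, let $V$ be a holomorphic vector bundle of rank three, and let $\theta:T\Xc\to V$ be a holomorphic bundle map. Give $W=\Oc\oplus V$ the Higgs field $\theta_v(a,\xi)=(0,a\theta(v))$. Suppose that
\begin{enumerate}
\item $c_1(W)^2=8\ch_2(W)$, and
\item for some K\"ahler class, every saturated subsheaf $0\ne\Fc\ne W$ preserved by the Higgs field has smaller slope than $W$.
\end{enumerate}
Then there are a representation $\rho:\pi_1^{\rm orb}(\Xc)\to\PU(3,1)$, a $\rho$-equivariant holomorphic map $f$ from the universal cover of $\Xc$ to $\Bb^3$, and an equivariant isomorphism $f^*T\Bb^3\cong V$ under which $df=\theta$.
\end{theorem}

\begin{proof}
This is~\cite[Theorem 1, Proposition 3.4, and Section 8]{Simpson}. Stability gives a Hermitian--Einstein metric for which $\Oc$ and $V$ are orthogonal, and (1) makes the associated connection projectively flat. The line $\Oc\subset W$ then defines $f$. The argument applies unchanged to compact orbifolds; see also~\cite{SimpsonV} for the orbifold correspondence.
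\end{proof}

\section{Invariant metrics of small area}

This section contains the one variable estimate. Let $\Db$ be the unit disk and let $\lambda(z)=(1-\abs{z}^2)^{-2}$, so that $\partial_z\partial_{\bar z}\log\lambda=2\lambda$. Let $\Lambda<\Aut(\Db)$ be the orientation preserving subgroup of the reflection group of a triangle with angles $\pi/2$, $\pi/5$, $\pi/7$. Integrals are taken with respect to Lebesgue measure.

\begin{theorem}\label{thm:disk}
Let $\gamma(z)\abs{dz}^2$ be a smooth $\Lambda$-invariant conformal metric on the complement of a closed discrete subset of $\Db$. Suppose that $\gamma/\lambda$ is bounded and that
$$
\partial_z\partial_{\bar z}\log\gamma\ge-2\gamma,\qquad\frac1\pi\int_{\Lambda\backslash\Db}\gamma=\frac1{210}.
$$
Then $\gamma\le\frac4{25}\lambda$.
\end{theorem}

\subsection{Properties of the triangle group}

For $v\in\Db$ and $0<b<1$, let $B(v,b)$ be the disk which becomes $\{\abs{z}^2<b\}$ when $v$ is moved to the origin by an automorphism. In the metric $4\lambda\abs{dz}^2$ of curvature $-1$, its radius $r$ satisfies
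$$
\cosh r=\frac{1+b}{1-b},\qquad\sinh^2r=\frac{4b}{(1-b)^2}.
$$
We use the following constants.
$$
\begin{array}{c|cccc}
n&1&2&5&7\\\hline
b_n&1/32&0.095&0.21&0.3\\
y_n&0&1/3&0.4&0.45
\end{array}
$$
A point $z$ has \emph{type} $n\in\{2,5,7\}$ and \emph{center} $v$ if $z\in B(v,y_nb_n)$, where $v$ is a vertex of the tiling whose stabilizer in $\Lambda$ has order $n$. Every other point has type $1$ and is its own center.

\begin{lemma}\label{lem:disks}
If $z$ has type $n$ and center $v$, then
$$
B(z,1/64)\subset B(v,b_n)\quad\text{and}\quad\frac1\pi\int_{B(v,b_n)}\gamma\le\frac n{210}.
$$
\end{lemma}

\begin{proof}
The inclusion follows from $\sqrt{y_nb_n}+1/8<\sqrt{b_n}$ and the triangle inequality for the pseudo-hyperbolic distance.

For $n\in\{2,5,7\}$, let $r_n$ be the distance from the vertex with angle $\pi/n$ to the opposite side of the triangle. By hyperbolic trigonometry,
$$
\cosh r_7=\frac{\cos(\pi/5)}{\sin(\pi/7)}>1.864,\qquad\cosh r_5=\frac{\cos(\pi/7)}{\sin(\pi/5)}>1.532,
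$$
$$
\cosh r_2=\sqrt{\cos^2(\pi/5)+\cos^2(\pi/7)}>1.21.
$$
In each case $\cosh r_n>(1+b_n)/(1-b_n)$. So $B(v,b_n)$ lies in the union of the $2n$ triangles at $v$, which make up $n$ fundamental domains.

Now let $z$ have type $1$, and let $r$ be the radius of $B(z,b_1)$. It is enough to show that every non-trivial $\phi\in\Lambda$ moves $z$ a distance $d\ge2r$. If $\phi$ fixes a vertex of order $n$, then
$$
\frac14\sinh^2\frac d2\ge\sin^2\Big(\frac\pi n\Big)\frac{y_nb_n}{(1-y_nb_n)^2}>0.0337>\frac{32}{961}=\frac14\sinh^2r.
$$

Suppose that $\phi$ fixes no vertex. Fold the segment from $z$ to $\phi(z)$ into a closed path in one triangle. This path meets all three sides, since otherwise the segment would lie in the open star of a vertex and $\phi$ would fix that vertex. Choose points $P$, $P_1$, $P_2$ of the path on the hypotenuse and on the two legs. Then $d$ is at least the perimeter of the triangle $PP_1P_2$. This perimeter is at least the distance between the reflections of $P$ in the two legs, which is twice the distance from $P$ to the right angle. So $d\ge2r_2>2r$.
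\end{proof}

\subsection{Proof of Theorem~\ref{thm:disk}}

We need a mean value inequality which takes rotational symmetry into account.

\begin{lemma}\label{lem:mean}
Suppose that $\log\sigma$ is subharmonic on $B(0,b)$ and invariant under rotation by $2\pi/n$, where $n\ge1$. If $\abs{z}^2=yb<b$, then
$$
\frac1\pi\int_{B(0,b)}\sigma\ge b\,(1-y^n)^2\Big(1-\frac{n-1}ny\Big)\sigma(z).
$$
\end{lemma}

\begin{proof}
By scaling we can assume that $b=1$. Write $\sigma(w)=s(w^n)$, so that $\log s$ is subharmonic, and let $\phi(\xi)=(\xi+z^n)/(1+\bar z^n\xi)$. Changing variables,
$$
\int_\Db\sigma=\frac1n\int_\Db(s\circ\phi)\abs{\phi}^{2/n-2}\abs{\phi'}^2.
$$
On the circle $\abs{\xi}^2=t$, the mean of $\log(s\circ\phi)$ is at least $\log\sigma(z)$, the mean of $\log\abs{\phi}^2$ is $\log\max\{t,y^n\}$, and the mean of $\log\abs{\phi'}^2$ is $2\log(1-y^n)$. By convexity of the exponential,
$$
\frac1\pi\int_\Db\sigma\ge\frac{\sigma(z)(1-y^n)^2}n\int_0^1\max\{t,y^n\}^{1/n-1}\,dt.
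$$
The last integral equals $y+n(1-y)$.
\end{proof}

Let $\kappa:=\sup\gamma/\lambda$. In any coordinate given by an automorphism of $\Db$, the function $\sigma=\gamma\lambda^\kappa$ satisfies
$$
\partial_z\partial_{\bar z}\log\sigma\ge-2\gamma+2\kappa\lambda\ge0.
$$
Since $\log\sigma$ is locally bounded above, it extends subharmonically across the discrete set. On $B(0,b)$ we have $\gamma\le\sigma\le(1-b)^{-2\kappa}\gamma$.

\begin{lemma}\label{lem:crude}
$\kappa<4$.
\end{lemma}

\begin{proof}
Suppose not, and put $b=1/(16\kappa)\le1/64$. Then $(1-b)^{2\kappa}\ge7/8$. By Lemma~\ref{lem:disks}, $\frac1\pi\int_{B(z,b)}\gamma\le1/30$ for every $z$. Moving $z$ to the origin and using Lemma~\ref{lem:mean} with $n=1$, we get
$$
\frac\gamma\lambda(z)\le\frac1{30\,b\,(1-b)^{2\kappa}}\le\frac{64}{105}\kappa.
$$
Taking the supremum over $z$ gives a contradiction.
\end{proof}

\begin{lemma}
$\kappa<0.16$.
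\end{lemma}

\begin{proof}
Let $z$ have type $n$. Move its center to the origin and write $\abs{z}^2=yb_n$, where $y\le y_n$. By Lemmas~\ref{lem:disks} and~\ref{lem:mean},
$$
(1-b_n)^{2\kappa}\,\frac\gamma\lambda(z)\le M_n(y):=\frac{n\,(1-yb_n)^2}{210\,b_n(1-y^n)^2\left(1-\frac{n-1}ny\right)}.
$$
For $n\ge2$ the function $M_n$ is increasing, because $2b_n\le(n-1)/n$. Taking the supremum over $z$, we find some $n\in\{1,2,5,7\}$ with
\begin{equation}\label{eqn:kappa}
\kappa(1-b_n)^{2\kappa}\le M_n(y_n).
\end{equation}
Direct evaluation gives the following bounds.
$$
\begin{array}{c|cccc}
n&1&2&5&7\\\hline
M_n(y_n)<&0.153&0.143&0.143&0.137\\
0.16\,(1-b_n)^{0.32}>&0.158&0.154&0.148&0.142
\end{array}
$$
Also $4(1-b_n)^8\ge4(0.7)^8>0.23$. So the log-concave function $t\mapsto t(1-b_n)^{2t}$ exceeds $M_n(y_n)$ at $t=0.16$ and at $t=4$, and hence on all of $[0.16,4]$. Now Equation~\eqref{eqn:kappa} and Lemma~\ref{lem:crude} give $\kappa<0.16$.
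\end{proof}

This proves Theorem~\ref{thm:disk}.

\section{The proof of Theorem~\ref{thm:main}}

\subsection{The orbifold}

Identify $\Lambda\backslash\Db$ with $\Pb^1$, and let $x_2,x_5,x_7$ be the cone points, labeled by their orders. Let $\tau(x,y)=(y,x)$, so that $(\Pb^1\times\Pb^1)/\tau=\Pb^2$. The diagonal maps to a conic, and $\{x_n\}\times\Pb^1$ maps to the line tangent to this conic at the image $o_n$ of $(x_n,x_n)$.

Blow up $\Pb^1\times\Pb^1$ at $(x_7,x_7)$ and let $Z$ be the quotient of the result by $\tau$. The map $p:Z\to\Pb^2$ contracts a curve $E$ to $o_7$ and is an isomorphism elsewhere. Let $D_3\subset Z$ be the strict transform of the conic, and let $D_2,D_5,D_7$ be those of the three lines. The complement of these five curves is $\Uc/\tau$, where
$$
\Uc:=\left\{(x,y):x,y\in\Pb^1\setminus\{x_2,x_5,x_7\},\ x\ne y\right\}.
$$

We define an orbifold $\Xc$ with underlying space $Z$ in which $D_n$ has order $n$ and $E$ has order $42$. Near $x_n$ we always use a coordinate on $\Pb^1$ centered at $x_n$. Near the diagonal we use the same coordinate on both factors.

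Along $E$, apart from one point $o$, the functions $x+y$ and $t^2$ are coordinates on $Z$, where $t=(x-y)/(x+y)$. In these coordinates $E=\{x+y=0\}$, $D_3=\{t^2=0\}$, and $D_7=\{t^2=1\}$. So outside $\{o,o_2,o_5\}$ the surface $Z$ is smooth and the five curves have normal crossings. There we obtain charts by taking roots of their local equations. At the three remaining points we use the following charts.
\begin{itemize}
\item At $o$, the blow-up has coordinates $(x-y,1/t)$, on which $\tau$ acts by $-1$. We take the chart $(w,1/t)$ with $w^{42}=x-y$. Its group is cyclic of order $84$.
\item At $o_2$, we take the chart $(z_1,z_2)$ with
$$
x+y=z_1^3+z_2^3,\qquad4xy=(z_1^3-z_2^3)^2,\qquad(x-y)^2=4z_1^3z_2^3.
$$
Its group has order $18$.
\item At $o_5$, let $\Phi_{12},\Phi_{20},\Phi_{30}$ be Klein's icosahedral binary forms, labeled by their degrees and scaled so that $\Phi_{30}^2+\Phi_{20}^3=\Phi_{12}^5$. We take the chart with
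$$
x+y=\Phi_{30},\qquad4xy=\Phi_{12}^5,\qquad(x-y)^2=-\Phi_{20}^3.
$$
This is the quotient map for the group of order $1800$ generated by the binary icosahedral group and the $30$th roots of unity.
\end{itemize}
Since $Z$ is projective, $\Xc$ is a compact K\"ahler orbifold. For later use, here are the charts at general points of the five curves:
\begin{equation}\label{eqn:charts}
\begin{aligned}
&(u,y),&&u^n=x,&&\text{along }D_n\text{ for }n=2,5,7,\\
&(u,w),&&u^3=(x-y)^2,\ w=x+y,&&\text{along }D_3,\\
&(w,t),&&w^{42}=x+y,&&\text{along }E.
\end{aligned}
\end{equation}

From now on $D_n$ and $E$ denote the reduced divisors on $\Xc$, and $T$ is the tangent bundle of $\Xc$. We realize $\Oc_{\Pb^2}(2)$ as the sheaf of expressions $c(x,y)\,\partial_x\partial_y$ with $c$ symmetric, where $\partial_x\partial_y$ is the usual local frame of $T\Pb^1\boxtimes T\Pb^1$. Define
$$
N:=p^*\Oc_{\Pb^2}(2)\otimes\Oc(-D_2-4D_5-6D_7-71E).
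$$
In the three charts of Equation~\eqref{eqn:charts}, this line bundle has the frames $u^{n-1}\partial_x\partial_y$, $\partial_x\partial_y$, and $w^{71}\partial_x\partial_y$, respectively. It will be the normal bundle of $f$.

Let $\ell$ be the pullback of the class of a line, and put $h=\ell/210$.

\begin{lemma}\label{lem:chern}
We have $c_1(K_\Xc)=103h-3E$ and $c_1(N)=-33h+E$. In units of $1/88200$,
$$
h^2=2,\qquad h\cdot E=0,\qquad E^2=-25,\qquad c_1(T)^2=20993,\qquad c_2(T)=6999.
$$
\end{lemma}

\begin{proof}
The first three numbers follow from $\ell^2=1$, $\ell\cdot E=0$, and $(42E)^2=-1/2$. Both $xy$ and $(x-y)^2$ vanish to order $84$ along $E$. So in rational cohomology
$$
D_2=105h,\qquad D_3=140h-28E,\qquad D_5=42h,\qquad D_7=30h-12E.
$$
This gives $c_1(N)$. The form $d(x+y)\wedge d\big((x-y)^2\big)=(x+y)^2\,d(x+y)\wedge d(t^2)$ vanishes to order $84+41$ along $E$. Hence
$$
c_1(K_\Xc)=-3\ell+D_2+2D_3+4D_5+6D_7+125E=103h-3E.
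$$

Finally, $c_2(T)$ is the orbifold Euler characteristic. The open stratum $\Uc/\tau$ has Euler characteristic $1$. Each of the five curves is a sphere containing three special points. The eight special points have groups of orders $10$, $14$, $35$, $126$, $294$, $84$, $18$, and $1800$. Since
$$
1-\Big(\frac12+\frac13+\frac15+\frac17+\frac1{42}\Big)+\Big(\frac1{10}+\frac1{14}+\frac1{35}\Big)=0,
$$
we obtain
\begin{equation*}
c_2(T)=\frac1{126}+\frac1{294}+\frac1{84}+\frac1{18}+\frac1{1800}=\frac{6999}{88200}.\qedhere
\end{equation*}
\end{proof}

\subsection{The immersion}

We first build the bundle to which Theorem~\ref{thm:simpson} will be applied.

\begin{lemma}\label{lem:extension}
There is an exact sequence of vector bundles $0\to T\to V\to N\to0$ on $\Xc$ which does not split over $\Xc\setminus E$.
\end{lemma}

\begin{proof}
The formula
$$
\iota\big((a\,dy+b\,dx)\otimes\partial_x\partial_y\big)=a\,\partial_x+b\,\partial_y
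$$
is independent of coordinates and commutes with $\tau$. So it defines an isomorphism $\iota:p^*\Omega^1_{\Pb^2}\otimes N\to T$ over $\Uc/\tau$. Let $\eta=a\,dy+b\,dx$ be a $\tau$-invariant form. We apply $\iota$ to the product of $\eta$ with the frame of $N$ in each of the charts~\eqref{eqn:charts}.

Along $D_n$, for $n=2,5,7$, the result is $\frac an\partial_u+u^{n-1}b\,\partial_y$. Since $a$ and $b$ are functions of $(u^n,y)$, this is holomorphic if and only if $a$ and $b$ are.

Along $D_3$, put $e=(a-b)/(x-y)$. Then $\eta=\frac12(a+b)\,dw-\frac14e\,d(u^3)$, and the result is $(a+b)\partial_w+\frac23eu\,\partial_u$. Since $a+b$ and $e$ are functions of $(u^3,w)$, this is holomorphic if and only if $\eta$ is a holomorphic form on $\Pb^2$.

Along $E$, the fields $\partial_x$ and $\partial_y$ have poles of order at most $42<71$. So the result is holomorphic whenever $\eta$ is holomorphic at $o_7$.

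By Hartogs' theorem, $\iota$ therefore extends holomorphically to $\Xc$. Moreover, for an open set $O\subset\Pb^2$, every section of $T\otimes N^{-1}$ over $p^{-1}(O)\setminus E$ comes from a holomorphic $1$-form on $O$.

Now pull back the Euler sequence $0\to\Omega^1_{\Pb^2}\to\Oc(-1)^3\to\Oc\to0$, tensor it with $N$, and push it out along $\iota$. This defines $V$. Its extension class is the image of the \v{C}ech cocycle of the Euler sequence. By the previous paragraph, a splitting over $\Xc\setminus E$ would make that cocycle a coboundary on $\Pb^2$. But the Euler sequence does not split.
\end{proof}

Let $\theta:T\to V$ be the inclusion and let $W=\Oc\oplus V$. By Lemma~\ref{lem:chern}, $c_1(W)=-136h+4E$. In units of $1/88200$,
$$
c_1(W)^2=36592,\qquad2\ch_2(W)=20993-2\cdot6999+2153=9148.
$$
Thus $c_1(W)^2=8\ch_2(W)$.

\begin{lemma}\label{lem:stable}
$W$ satisfies the stability condition of Theorem~\ref{thm:simpson}.
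\end{lemma}

\begin{proof}
Write $\deg\Fc=210\,c_1(\Fc)\cdot\ell$. Then $\deg T=-103$, $\deg N=-33$, and $\deg W=-34\cdot4$. The divisors $D_2,D_3,D_5,D_7$ have degrees $105,140,42,30$. So every effective divisor not supported on $E$ has degree at least $30$.

We claim that a saturated rank one subsheaf of $T$ has degree at most $-105$. Such a subsheaf comes from a foliation $\Oc(1-k)\to T\Pb^2$ with isolated singularities, where $k\ge0$. A vector field transverse to a curve of order $n$ acquires a pole of order $n-1$ in the chart, while a non-vanishing field tangent to the curve stays holomorphic and non-vanishing. So the degree is
$$
210(1-k)-\sum(n-1)\deg D_n,
$$
where the sum is over the curves $D_n$ which are not invariant. The conic contributes $280$ to this sum, and each line contributes at least $105$. The claim is now clear for $k\ge2$. For $k=1$, a non-zero vector field on $\Pb^2$ cannot preserve a conic and three of its tangent lines. For $k=0$, the foliation is a pencil of lines, so the conic and at least one of the three lines are not invariant. This proves the claim.

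Now let $0\ne\Fc\ne W$ be saturated and preserved by the Higgs field. We show that
\begin{equation}\label{eqn:gap}
\deg\Fc\le-34\rank\Fc-1.
\end{equation}
If $\Fc\not\subset V$, then $\Fc$ contains $T$. So it has rank three and degree at most $-103$. If $\Fc=V$, its degree is $-136$. If $\Fc\subset V$ has rank two, then either $\Fc=T$ or $\deg\Fc\le-105-33$. If $\Fc\subset T$ has rank one, the claim applies.

In the remaining case, $\Fc\subset V$ has rank one and maps isomorphically to $N(-B)$ for an effective divisor $B$. By Lemma~\ref{lem:extension}, $B$ is not supported on $E$. So $\deg\Fc\le-63$. This proves Equation~\eqref{eqn:gap}.

Finally, fix a K\"ahler class $\omega$. The $\omega$-slopes of subsheaves of $W$ are bounded above. So Equation~\eqref{eqn:gap} gives stability for the K\"ahler class $\ell+\epsilon\omega$ when $\epsilon>0$ is small.
\end{proof}

Theorem~\ref{thm:simpson} now provides $\rho$ and $f$. In every chart, $f$ is an immersion with normal bundle $N$. In particular, $\rho$ is injective on the local groups of $\Xc$. By Selberg's lemma, the image of $\rho$ has a torsion-free subgroup of finite index. The corresponding finite cover $X$ of $\Xc$ is a smooth projective surface, and its universal cover $\widetilde X$ is the domain of $f$.

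The induced metric and the second fundamental form $A$ descend to $\Xc$. By Lemmas~\ref{lem:curvature} and~\ref{lem:chern}, the form associated to $R$ represents the class
\begin{equation}\label{eqn:class of R}
\tfrac14\big(c_1(K_\Xc)+3c_1(N)\big)=h.
\end{equation}
In particular, $A$ does not vanish identically.

\subsection{The second fundamental form}

We pull everything back to $\Uc$.

\begin{lemma}\label{lem:A}
There is a constant $c\ne0$ such that
$$
A(v,v)=dx(v)\,dy(v)\,\nu,\quad\text{where}\quad\nu=c\,\partial_x\partial_y.
$$
\end{lemma}

\begin{proof}
Write $A=(a\,dx^2+c\,dx\,dy+a'\,dy^2)\otimes\partial_x\partial_y$, and fix $y\notin\{x_2,x_5,x_7\}$. Then $a\,dx$ is a holomorphic $1$-form on $\Pb^1\setminus\{x_2,x_5,x_7,y\}$.

Near $x_n$, boundedness of $A(\partial_u,\partial_u)$ gives $a=O(\abs{x}^{1/n-1})$. Near $x=y$ we have $\partial_x=\partial_w+\frac23u^{-1/2}\partial_u$, so $a=O(\abs{x-y}^{-2/3})$. Thus all four singularities are removable, and $a=0$. By symmetry, $a'=0$.

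Boundedness of $A(\partial_u,\partial_y)$ near $x_n$, and of $A(\partial_w,\partial_w)$ near $x=y$, now shows that $c(\cdot,y)$ is bounded and hence constant. By symmetry, $c$ is constant.
\end{proof}

The metric $\lambda\abs{dz}^2$ descends to a metric $\mu(x)\abs{dx}^2$ on $\Pb^1\setminus\{x_2,x_5,x_7\}$. Near $x_n$ it is comparable to $\abs{d(x^{1/n})}^2$. Using the norms induced by $f$, define functions on $\Uc$ by
$$
\Psi:=\mu(x)\norm{dx}^2,\qquad\Theta:=\frac{\norm{\nu}^2\norm{dy}^2}{4\mu(x)}.
$$
They do not depend on the choice of coordinates. Let $U$ be the maximum of $\norm{A(v,v)}^2$ over the unit tangent bundle of $X$. By Lemma~\ref{lem:A},
\begin{equation}\label{eqn:U}
U\le4\,(\sup\Theta)(\sup\Psi).
\end{equation}

\begin{lemma}\label{lem:bounded}
$\Psi$ and $\Theta$ are bounded.
\end{lemma}

\begin{proof}
Put $\xi=x^{1/n}$ near $x_n$ and $\xi=x$ elsewhere. For $\Psi$, we must show that every branch of $d\xi$ is locally bounded in the charts of $\Xc$. Away from $D_3\cup E$, the function $\xi$ is holomorphic. Along $D_3$, away from its special points, $\xi=\frac12(w\pm u^{3/2})$.

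Along $E\setminus\{o\}$, $\xi$ is a constant multiple of $w^6(1\pm t)^{1/7}$. Here $t=u^{3/2}$ at $E\cap D_3$, and $(1\pm t)^{1/7}$ is holomorphic in the chart at $E\cap D_7$. At $o$, $\xi$ is a constant multiple of $w^6(1\pm1/t)^{1/7}$. In all these cases $d\xi$ is bounded.

In the charts at $o_2$ and $o_5$, the function $\xi$ is homogeneous of degree $3/2$ and $6$, respectively. By the cases already treated, $d\xi$ is bounded on a small sphere around the origin. By homogeneity, it is bounded inside that sphere. So $\Psi$ is bounded.

Next,
$$
4\Theta=\frac{\norm{\nu}^2}{\mu(x)\mu(y)}\cdot(\Psi\circ\tau).
$$
Away from $E$, the first factor is comparable to the squared norm of a local frame of $N$. Near $E$, it is comparable to the squared norm of $(xy)^{6/7}\partial_x\partial_y$. This is a holomorphic section of $N$, because $(xy)^{6/7}$ has divisor $6D_7+72E$.
\end{proof}

\begin{lemma}\label{lem:Psi}
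$\Psi\le1+U/2$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector orthogonal to $\ker dx$. Then $\Lc(\log\mu(x);e)=2\Psi$, so Lemma~\ref{lem:curvature}(3) gives
$$
\Lc(\log\Psi;e)\ge2\Psi-2-U.
$$
Let $s$ be the canonical section of $\Oc(D_2+D_3+D_5+D_7+E)$, and choose a smooth metric on this bundle with $\norm{s}\le1$. There is a constant $C$ such that, on $\Uc$, we have $\Lc(\log\norm{s}^2;v)\ge-C$ for all unit vectors $v$.

Fix $\epsilon>0$. By Lemma~\ref{lem:bounded}, the function $\Psi\norm{s}^{2\epsilon}$ attains its maximum in $\Uc$. At a maximum point, $2\Psi\le2+U+C\epsilon$. Hence $\Psi\norm{s}^{2\epsilon}\le1+U/2+C\epsilon/2$ everywhere. Now let $\epsilon\to0$.
\end{proof}

In the next lemma the terms coming from the curvature of the ball cancel. This is what allows us to use Theorem~\ref{thm:disk} without knowing the induced metric.

\begin{lemma}\label{lem:Theta}
$\Theta\le4/25$.
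\end{lemma}

\begin{proof}
Fix $y\notin\{x_2,x_5,x_7\}$ and let $\gamma(x)\abs{dx}^2$ be the restriction of $R$ to $(\Pb^1\times\{y\})\cap\Uc$. Let $e$ be a unit vector orthogonal to $\partial_x$. Since $A(\partial_x,\partial_x)=0$,
$$
\gamma=\norm{A(\partial_x,e)}^2=\tfrac14\norm{\nu}^2\norm{dy}^2=\Theta\,\mu.
$$
By parts (1) and (3) of Lemma~\ref{lem:curvature},
$$
\partial_x\partial_{\bar x}\log\gamma\ge\big(\norm{\partial_x}^2-\gamma\big)-\big(\norm{\partial_x}^2+\gamma\big)=-2\gamma.
$$
The curve $\Pb^1\times\{y\}$ maps isomorphically onto a line in $\Pb^2$ which misses $o_7$ and is not an orbifold curve. So Equation~\eqref{eqn:class of R} gives
$$
\frac1\pi\int_{\Pb^1}\gamma=h\cdot\ell=\frac1{210}.
$$
By Lemma~\ref{lem:bounded}, $\gamma/\mu$ is bounded. Thus Theorem~\ref{thm:disk} applies to the lift of this metric to $\Db$.
\end{proof}

Combining Equation~\eqref{eqn:U} with Lemmas~\ref{lem:Psi} and~\ref{lem:Theta}, we get $U\le\frac{16}{25}(1+U/2)$. That is,
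\begin{equation}\label{eqn:main estimate}
\norm{A(v,v)}^2\le\frac{16}{17}\quad\text{for every unit vector }v.
\end{equation}

\subsection{Convex co-compactness}

It remains to deduce the three assertions of Theorem~\ref{thm:main} from Equation~\eqref{eqn:main estimate}. We now regard $\rho$ as a representation of $\pi_1(X)$.

\begin{lemma}\label{lem:convex}
For $q\in\Bb^3$, let $\varphi_q:=\cosh\dist_{\Bb^3}(q,f(\cdot))$. Then $\varphi_q''\ge\varphi_q/36$ along every unit speed geodesic of $\widetilde X$.
\end{lemma}

\begin{proof}
The curvature of $\Bb^3$ is at most $-1$. So the function $F=\cosh\dist_{\Bb^3}(q,\cdot)$ satisfies ${\rm Hess}\,F(v,v)\ge F$ for unit vectors $v$. Also $\norm{\nabla F}\le F$. Hence $\varphi_q''\ge(1-\sqrt{16/17})\,\varphi_q$, and $1-\sqrt{16/17}>1/36$.
\end{proof}

Apply the lemma with $q=f(z)$ along a minimizing geodesic from $z$ to $w$. Comparison with $\cosh(t/6)$ gives
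$$
\dist_{\Bb^3}(f(z),f(w))\ge\tfrac16\dist_{\widetilde X}(z,w).
$$
The upper bound in (1) holds because $f$ is an isometric immersion. So $f$ is a proper embedding. By the Gauss equation, the sectional curvatures of $X$ are at most $-1+16/17<0$. Thus $\widetilde X$ is diffeomorphic to $\Rb^4$, is Gromov hyperbolic, and is compactified by a closed $4$-ball. Since $f$ is a quasi-isometric embedding, it extends to a topological embedding of this compactification, see~\cite[Chapter III.H, Section 3]{BH}. This proves (1).

The group $\pi_1(X)$ acts freely and co-compactly on $\widetilde X$. So $\rho$ is faithful and its orbit maps are quasi-isometric embeddings, which means that it is convex co-compact. Its limit set is the three-sphere $f(\partial_\infty\widetilde X)$.

Each $\varphi_q$ is proper, and by Lemma~\ref{lem:convex} it has positive definite Hessian. So it has exactly one critical point, which is non-degenerate. Equivalently, the normal exponential map of $f$ is a diffeomorphism onto $\Bb^3$. By equivariance, $\rho(\pi_1(X))\backslash\Bb^3$ is diffeomorphic to the total space of $N$ over $X$.

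\begin{lemma}
$\rho(\pi_1(X))$ is Zariski dense in $\PU(3,1)$.
\end{lemma}

\begin{proof}
Suppose not. The group is discrete and non-elementary, so it fixes no point of $\overline{\Bb^3}$. It therefore preserves a proper totally geodesic subspace, which is real hyperbolic of dimension at most three or complex hyperbolic of dimension at most two~\cite{CG}. The boundary of this subspace contains the limit set, which is a three-sphere. So the subspace is the zero set in $\Bb^3$ of a complex affine function $\beta$.

The holomorphic function $\beta\circ f$ tends to zero at infinity, and so it vanishes by the maximum principle. Then $A=0$, contradicting Equation~\eqref{eqn:class of R}.
\end{proof}

This proves (2). The ratio of Chern numbers in (3) is given by Lemma~\ref{lem:chern}.

Finally, suppose that $\pi_1(X)$ is isomorphic to a lattice in $\PU(m,1)$. Since $\pi_1(X)$ is torsion-free, word hyperbolic, and of cohomological dimension four, the lattice is uniform and $m=2$. Then $X$ is homotopy equivalent to a compact quotient of $\Bb^2$, so its signature is $\pm c_2(X)/3$. By the signature theorem, $c_1^2(X)/c_2(X)$ equals $1$ or $3$. This contradiction completes the proof of Theorem~\ref{thm:main}.

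\end{document}
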